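\documentclass[12pt,a4paper]{amsproc}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\title[Prescribed resonances for surfaces with one cusp]{Prescribed resonances for hyperbolic surfaces with one cusp and multiple poles of the Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

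\begin{document}

\begin{abstract}
The resonances of a hyperbolic surface of finite area with one cusp are the poles of its Eisenstein series in the half-plane $\Re s<\frac12$. We show that any finite part of the non-real resonance spectrum can be prescribed. Given finitely many points with multiplicities in a compact subset $K$ of the quadrant $\Re s<\frac12$, $\Im s>0$, there is in every sufficiently large genus a surface whose resonances in $K$ are exactly these points, with these multiplicities as pole orders. In particular every non-real point of the half-plane is a pole of any given order of some Eisenstein series, and a zero of that order of a Selberg zeta function. In each fixed genus $g\geq1$ we obtain a pole of order $3g-2$ at any given point of an unbounded region. The surfaces with a pole of this order are dense in a non-empty open subset of Teichm\"uller space.
\end{abstract}

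\maketitle
\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

In the spectral theory of a non-compact hyperbolic surface of finite area the eigenvalues of the Laplacian have to be supplemented by resonances, the poles of the Eisenstein series to the left of the critical line. For the modular group these are the non-trivial zeros of $\zeta(2s)$. Their position is then the subject of the Riemann hypothesis, and their order that of the conjecture that these zeros are simple. For a general group Selberg \cite{Se89} showed that the resonances lie in a vertical strip and found the asymptotics of the sum of their distances from the critical line, see \cite{K15} for higher dimensions. Together with the eigenvalues they determine the surface up to finitely many possibilities \cite{M92}. Their motion under deformations of the group or of a character has been studied by perturbation theory \cite{PS92}, \cite{BFM13} and numerically \cite{A07}, \cite{LS18}. In this paper we treat the inverse problem: which finite configurations of points, and which pole orders, occur for some hyperbolic surface?

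For eigenvalues, and for metrics of variable curvature on closed manifolds of dimension at least three, the corresponding problem was solved by Colin de Verdi\`ere \cite{CdV87}. In constant curvature only finitely many parameters are available in each genus. We know of no earlier prescription theorem for the resonances of such surfaces, and of no cofinite Fuchsian group whose Eisenstein series has been shown to have a non-real multiple pole. We prove that, apart from the symmetry under complex conjugation, there is no restriction on any finite part of the non-real resonance spectrum, already for surfaces with a single cusp. A pole of order $m$ gives a Jordan block of size $m$ of the Laplacian on the resonant states. For comparison, the non-real Ruelle resonances of a compact hyperbolic surface never carry a non-trivial Jordan block \cite{GHW18}.

The non-real resonances correspond to the zeros of a Dirichlet series whose terms belong to the geodesics running from the cusp back to the cusp. This is classical, and was extended to variable curvature by Bonthonneau \cite{B18}. We use Penner's coordinates \cite{P87} to construct surfaces on which finitely many of these geodesics, of freely chosen lengths, dominate the series. The Maass--Selberg relation shows that they still dominate beyond the half-plane of convergence. The resulting exponential sums have positive coefficients, but by a theorem of Landau this is no restriction away from the real axis. The last step, from approximate to exact zeros, uses Brouwer's fixed point theorem in the way introduced in \cite{CdV87}.

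We proceed as follows. Section 2 collects the facts on Eisenstein series which we need and states the prescription theorem. In Section 3 we study the Dirichlet series as a function of Penner's lambda lengths and show that in large genus it approximates any given exponential sum. In Section 4 we place the zeros of these sums and complete the proof. Section 5 treats a fixed genus $g$. There we construct poles of order $3g-2$ and deduce that a single surface can have infinitely many arbitrarily tight clusters of resonances.

\section{The Eisenstein series and its resonances for surfaces with one cusp}

Throughout, $\Gamma\subset PSL(2,\R)$ is a torsion free Fuchsian group such that $M_\Gamma=\Gamma\backslash\HH$ has finite area, genus $g\geq1$ and exactly one cusp. Here $\HH=\{z:\Im z>0\}$. We normalize $\Gamma$ so that the stabilizer $\Gamma_\infty$ of $\infty$ is generated by $z\mapsto z+1$, and we write $s=\sigma+it$. For $\sigma>1$ the Eisenstein series is
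$$E(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}(\Im\gamma z)^s .$$
Let $\cC=\Gamma\infty\setminus\{\infty\}\subset\R$ be the set of finite cusps. If $x=\gamma^{-1}\infty\in\cC$, we denote by $c(x)$ the absolute value of the lower left entry of $\gamma$. It depends only on $x$ modulo $1$, and
\begin{equation}\label{height}
\Im\gamma z=\frac{\Im z}{c(x)^2|z-x|^2}.
\end{equation}
The constant term of $E$ at height $y$ is $y^s+\varphi(s)y^{1-s}$, where
\begin{equation}\label{phi}
\varphi(s)=\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}\,D_\Gamma(s),\qquad D_\Gamma(s)=\sum_{x\in\cC/\Z}c(x)^{-2s}.
\end{equation}
The following results of Selberg can be found in \cite[Chapters 3, 6 and 10]{I02} and \cite{H83}.

\begin{theorem}\label{classical}
The functions $E(z,s)$ and $\varphi(s)$ extend meromorphically to $s\in\C$. Their poles in $\sigma>\frac12$ lie in $(\frac12,1]$, and
$$E(z,s)=\varphi(s)E(z,1-s),\qquad \varphi(s)\varphi(1-s)=1.$$
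The non-real zeros of the Selberg zeta function $Z_\Gamma$ in $\sigma<\frac12$ are the non-real poles of $\varphi$ there, with the same multiplicities. For $\sigma>\frac12$, $t\neq0$ and $Y\geq1$ the function $E^Y$, obtained from $E$ by removing the constant term above height $Y$, satisfies the Maass--Selberg relation
\begin{equation}\label{MS}
\|E^Y(\cdot,s)\|^2=\frac{Y^{2\sigma-1}-|\varphi(s)|^2Y^{1-2\sigma}}{2\sigma-1}+\frac{\overline{\varphi(s)}Y^{2it}-\varphi(s)Y^{-2it}}{2it}.
\end{equation}
\end{theorem}

The range $Y\geq1$ is admissible for every $\Gamma$. Indeed, by Shimizu's lemma \cite{Sh63} one has $c(x)\geq1$ for all $x\in\cC$, so that $\Gamma_\infty\backslash\{\Im z>1\}$ embeds in $M_\Gamma$.

\begin{definition}
A point $\rho$ with $\Re\rho<\frac12$ is a \emph{resonance of order $m$} of $M_\Gamma$ if $s\mapsto E(\cdot,s)$ has a pole of order exactly $m\geq1$ at $\rho$.
\end{definition}

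Since $E(z,\bar s)=\overline{E(z,s)}$, the resonances are symmetric with respect to the real axis.

\subsection{Prescribed resonances}

Our main result is the following.

\begin{theorem}\label{main}
Let $K$ be a compact subset of $\{s:\Re s<\frac12,\ \Im s>0\}$, let $\rho_1,\dots,\rho_n\in K$ be distinct, and let $m_1,\dots,m_n$ be positive integers. Then there is $g_0$ such that for every $g\geq g_0$ there is a hyperbolic surface $M_\Gamma$ of genus $g$ with one cusp with these properties:
\begin{itemize}
\item $\rho_j$ is a resonance of order $m_j$ for $1\leq j\leq n$,
\item there is no other resonance in $K$.
\end{itemize}
Equivalently, the zeros of $Z_\Gamma$ in $K$ are exactly the points $\rho_j$, with multiplicities $m_j$.
\end{theorem}

\begin{remark}
Real points have to be excluded. By (\ref{phi}) the function $\varphi$ is positive on $(1,\infty)$, so no negative real number is a resonance.
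\end{remark}

\begin{remark}
Let $\sum_{j=1}^m u_j(z)(s-\rho)^{-j}$ be the principal part of $E$ at a resonance of order $m$, and put $u_j=0$ for $j>m$. The equation $\Delta E=s(1-s)E$ for the positive Laplacian gives
$$\bigl(\Delta-\rho(1-\rho)\bigr)u_j=(1-2\rho)u_{j+1}-u_{j+2}.$$
Hence $\Delta$ acts on the span of $u_1,\dots,u_m$ as a single Jordan block of size $m$.
\end{remark}

Theorem \ref{main} will be proved in Section 4. As a first step we translate it into a statement on the series $D_\Gamma$ and derive two estimates for this series which do not depend on $\Gamma$.

\subsection{Uniform bounds for the Dirichlet series}

Put $\cQ=\{s:\sigma>\frac12,\ t>0\}$.

\begin{lemma}\label{normal}
The functions $D_\Gamma$ are holomorphic in $\cQ$. On each compact subset of $\cQ$ they are bounded by a constant independent of $\Gamma$ and of its genus. For $s_0\in\cQ$ the point $1-\bar s_0$ is a resonance of order $m$ if and only if $D_\Gamma$ has a zero of order $m$ at $s_0$.
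\end{lemma}

\begin{proof}
The quotient of gamma functions in (\ref{phi}) is holomorphic and without zeros in $\cQ$, so we may argue with $\varphi$. The left side of (\ref{MS}) is non-negative. For $Y=1$ this gives $|\varphi|^2\leq1+(2\sigma-1)|\varphi|/t$, and hence
$$|\varphi(s)|\leq1+\frac{2\sigma-1}{t}\qquad(s\in\cQ).$$
Moreover $E(z,1-s)=E(z,s)/\varphi(s)$. The numerator is holomorphic at $s_0$, and $E(\cdot,s_0)\neq0$ because its constant term does not vanish. So the order of the pole of $E$ at $1-s_0$, and therefore at $1-\bar s_0$, is the order of the zero of $\varphi$ at $s_0$.
\end{proof}

The images of $\{\Im z\geq1\}$ under $\Gamma$ attach a horoball to each cusp. The one at $x\in\cC$ has Euclidean diameter $c(x)^{-2}$. The \emph{lambda length} of two distinct cusps is $e^{d/2}$, where $d$ is the distance between their horoballs. It is invariant under $\Gamma$, and
\begin{equation}\label{lambda}
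\lambda(\infty,x)=c(x),\qquad\lambda(x,x')=c(x)\,c(x')\,|x-x'|\qquad(x,x'\in\cC).
\end{equation}
By invariance every lambda length is one of the numbers $c(x)$, and so is at least $1$. Distinct cusps with $c\leq X$ are therefore at least $X^{-2}$ apart, and there are at most $X^2$ of them modulo $1$. Partial summation gives
\begin{equation}\label{tail}
\sum_{x\in\cC/\Z,\ c(x)\geq X}c(x)^{-2\sigma}\leq2\sigma\int_X^\infty u^{1-2\sigma}\,du\leq2X^{2-2\sigma}\qquad(\sigma\geq2).
\end{equation}

\section{Lambda lengths and deformations of the Dirichlet series}

An ideal triangulation of the surface of genus $g$ with one puncture has $6g-3$ edges and $4g-2$ triangles. By Penner's theorem \cite[Theorem 3.1]{P87} the lambda lengths of its edges identify with $\R_{>0}^{6g-3}$ the space of marked complete hyperbolic structures of finite area together with a horocycle around the cusp. (Penner's lambda lengths differ from ours by a factor $\sqrt2$.) For $\underline\lambda=(\lambda_e)\in\R_{>0}^{6g-3}$ the horocycle has length
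\begin{equation}\label{h}
h(\underline\lambda)=\sum_{\text{triangles}}\Bigl(\frac a{bc}+\frac b{ca}+\frac c{ab}\Bigr),
\end{equation}
where $a,b,c$ are the lambda lengths of the three sides. Multiplying $\underline\lambda$ by a constant changes only the horocycle. We denote by $\Gamma(\underline\lambda)$ the corresponding group, normalized as in Section 2, and by $D_{\underline\lambda}$ its Dirichlet series. The horocycle used in (\ref{lambda}) has length $1$. In the sense of (\ref{lambda}) the edge $e$ therefore has lambda length $h(\underline\lambda)\lambda_e$, which we call its \emph{normalized length}.

We lift the triangulation to $\HH$. Let $\dots<x_{-1}<x_0=0<x_1<\dots$ be the cusps joined to $\infty$ by an edge, and put $c_i=c(x_i)$. Each edge of the surface has two ends. It thus accounts for two of the points $x_i$ modulo $1$, and for these $c_i$ is its normalized length. The cusps are labelled by the vertices of the lifted triangulation. With this labelling $x$ and $c(x)$ are continuous functions of $\underline\lambda$, and the order of the cusps on $\R$ does not depend on $\underline\lambda$.

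\subsection{Dependence on the lambda lengths}

The continuity of the Eisenstein series on Teichm\"uller space is well known. We include a proof of the statement we use.

\begin{lemma}\label{cont}
If $\underline\lambda\to\underline\lambda^0$ in $\R_{>0}^{6g-3}$, then $D_{\underline\lambda}\to D_{\underline\lambda^0}$ locally uniformly in $\cQ$.
\end{lemma}

\begin{proof}
By Lemma \ref{normal} and Vitali's theorem it suffices to prove convergence for each $s$ with $\sigma\geq2$. Let $\Lambda$ bound the normalized lengths of the edges near $\underline\lambda^0$, and let $\eps>0$. We call $|x'-x''|$ the width of a lifted edge with endpoints $x',x''$; vertical edges have infinite width. At $\underline\lambda^0$ an edge of finite width at least $\eps$ has $c(x')c(x'')\leq\Lambda/\eps$ by (\ref{lambda}). Hence the set $\mathcal F$ of triangles with a side of width at least $\eps$ is finite modulo $1$.

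Let $x\in\cC$ not be a vertex of a triangle in $\mathcal F$. The geodesic from $\infty$ to $x$ crosses finitely many edges, and the last of them has width less than $\eps$. The first crossed edge of width less than $\eps$ is a side of a triangle in $\mathcal F$, and $x$ lies between its endpoints $x',x''$. Only finitely many such sides exist modulo $1$, so they all keep a width less than $\eps$ in some neighbourhood of $\underline\lambda^0$. In this neighbourhood
$$1\leq\lambda(x,x')\lambda(x,x'')\leq c(x)^2\,\lambda(x',x'')\,|x'-x''|\leq c(x)^2\Lambda\eps .$$
By (\ref{tail}) all these cusps together contribute at most $2(\Lambda\eps)^{\sigma-1}$ to $D_{\underline\lambda}(s)$. The other terms are finite in number and continuous in $\underline\lambda$.
\end{proof}

\subsection{Acute triangulations}

We call $\underline\lambda$ \emph{acute} if $a^2<b^2+c^2$ for the lambda lengths $a,b,c$ of the sides of each triangle, taken in any order. Let
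$$B_i=\{z\in\C:|z-x_i|<1/c_i\}.$$
The next lemma is a simple case of the duality between the Ford domain and the canonical cell decomposition \cite{EP88}, \cite{P87}.

\begin{lemma}\label{ford}
Let $\underline\lambda$ be acute.
\begin{itemize}
\item[(i)] If $x\in\cC$, $L>0$ and the point $x+i/L$ lies in none of the discs $B_j$, then $c(x)\geq L$.
\item[(ii)] If the normalized lengths of all edges lie in $[a,b]$, then $c(x)\geq2a^2/b$ for every $x\in\cC$ which is not one of the $x_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $F=\HH\setminus\bigcup_jB_j$. If $z\in F$ and $x_j\leq\Re z\leq x_{j+1}$, then
$$|z-x_j|^2+|z-x_{j+1}|^2\geq\frac{c_j^2+c_{j+1}^2}{c_j^2c_{j+1}^2}>\frac{\lambda(x_j,x_{j+1})^2}{c_j^2c_{j+1}^2}=|x_j-x_{j+1}|^2 .$$
So $z$ lies strictly above the geodesic from $x_j$ to $x_{j+1}$. Hence every closed triangle which meets $F$ has $\infty$ as a vertex.

Now let $z\in F$ lie in the triangle $\mathcal T$ with vertices $\infty,x_j,x_{j+1}$, and let $\gamma z$ be a point of maximal height in its orbit. By (\ref{height}) we have $\gamma z\in F$. Thus $\gamma\mathcal T$ has the vertex $\infty$, that is $\gamma^{-1}\infty\in\{\infty,x_j,x_{j+1}\}$. As $z\notin B_j\cup B_{j+1}$, formula (\ref{height}) gives $\Im\gamma z\leq\Im z$. Every point of $F$ therefore has maximal height in its orbit. For $z=x+i/L$ this says, again by (\ref{height}), that $L/c(x)^2\leq1/L$. This is (i).

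In (ii) we may apply (i) with $L=a$ to every cusp, so all lambda lengths are at least $a$. Let $x_j<x<x_{j+1}$, and suppose that $x_j$ is the nearer endpoint, the other case being symmetric. Then
$$a\leq c(x)c_j|x-x_j|\leq c(x)\,c_j\,\frac{\lambda(x_j,x_{j+1})}{2c_jc_{j+1}}\leq c(x)\,\frac b{2a}.$$
\end{proof}

\subsection{Surfaces of large genus with a few short edges}

\begin{proposition}\label{approx}
Let $K\subset\cQ$ be compact, let $k\geq1$ be an integer and let $A,\eps>0$. There are $R>0$ and $g_0$ with the following property. For every $g\geq g_0$ there are an ideal triangulation in genus $g$ and a continuous map $\underline\ell\mapsto\underline\lambda(\underline\ell)$ from $[0,A]^k$ to $\R_{>0}^{6g-3}$ such that
$$\Bigl|\tfrac12R^{2s}D_{\underline\lambda(\underline\ell)}(s)-\sum_{j=1}^ke^{-s\ell_j}\Bigr|\leq\eps\qquad\bigl(s\in K,\ \underline\ell\in[0,A]^k\bigr).$$
\end{proposition}

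\begin{proof}
Choose $\sigma_0>\frac12$ with $K\subset\{\sigma>\sigma_0\}$, and put $\delta=\frac1{48k}$. We fix $R$ so large that
\begin{equation}\label{kappa}
\kappa:=\frac{4\zeta(2\sigma_0)}{R\delta}\leq\min\Bigl\{\frac12,\frac\eps{4k}\Bigr\}.
\end{equation}
In particular $R\geq2/\delta=96k$. From now on $g$ is large in terms of $k$, $A$ and $R$.

\smallskip
\emph{The surfaces.} Identify the opposite sides of a regular $4g$-gon by translations. This gives a surface of genus $g$ with a single vertex, which we take as the puncture. The sides become $2g$ loops. The half turn of the polygon reverses each loop, so the two ends of a loop are opposite in the cyclic order of all $4g$ ends around the puncture. We number the loops so that this order is $a_1,\dots,a_{2g},a_1,\dots,a_{2g}$, and we triangulate the polygon by diagonals in any way.

Let $q=\lfloor2g/k\rfloor$. The edges $a_q,a_{2q},\dots,a_{kq}$ will be called \emph{short}, and so will the points $x_i$ and the discs $B_i$ which belong to them. Between two consecutive short points there are at least $q\geq2$ intervals $[x_i,x_{i+1}]$. Any two sides of a triangle have neighbouring ends, so no triangle has two short sides. Hence exactly $2k$ triangles have a short side.

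We give the edge $a_{jq}$ the lambda length $r_j=Re^{\ell_j/2}$, and all edges which are not short a common lambda length $L$. By (\ref{h})
$$h=\sum_{j=1}^k\Bigl(\frac4{r_j}+\frac{2r_j}{L^2}\Bigr)+\frac{3(4g-2-2k)}L .$$
As a function of $L$ this decreases strictly from $\infty$ to $\sum4/r_j\leq\frac12$. So there is a unique $L$ with $h=1$, and it depends continuously on $\underline\ell$. This defines $\underline\lambda(\underline\ell)$, and its entries are the normalized lengths. For large $g$ we have $h>1$ at $L=6g$ and $h<1$ at $L=48g$, so that
\begin{equation}\label{L}
\max_jr_j\leq6g\leq L\leq48g .
\end{equation}
In particular $\underline\lambda(\underline\ell)$ is acute.

By (\ref{lambda}) the interval $[x_i,x_{i+1}]$ has length at least $1/L$, unless the edge from $x_i$ to $x_{i+1}$ is short. The latter happens for $2k$ intervals modulo $1$. For large $g$ two distinct short points therefore have distance at least
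$$\frac{q-2k}L\geq\frac{g/k}{48g}=\delta .$$
The short discs have radius at most $1/R\leq\delta/2$, so they are disjoint.

\smallskip
\emph{A reduction of the cusps.} Suppose that $x\in\cC$ lies in the short disc with centre $u$ and that $x\neq u$. Choose $\gamma\in\Gamma$ with $\gamma u=\infty$ and put $x'=\gamma x$. The class of $x'$ modulo $1$ depends only on that of $x$, and
$$c(x')=\lambda(u,x)=c(u)\,|x-u|\,c(x)<c(x).$$
Only finitely many classes have $c$ below a given bound, so the iteration of $x\mapsto x'$ terminates. It ends either at a short point or at a cusp outside all short discs. The remaining discs $B_i$ have radius $1/L$. In the second case Lemma \ref{ford}(i) therefore applies to the last cusp, and we get $c(x)\geq L$ for the cusp we started from.

Let $\cC_n\subset\cC/\Z$ consist of the classes which reach a short point after exactly $n\geq0$ steps, and put
$$D^0(s)=\sum_{n=0}^\infty\ \sum_{x\in\cC_n}c(x)^{-2s}.$$
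The term $n=0$ equals $2R^{-2s}\sum_je^{-s\ell_j}$. By (\ref{tail}) and (\ref{L})
\begin{equation}\label{far}
|D_{\underline\lambda(\underline\ell)}(s)-D^0(s)|\leq2(6g)^{2-2\sigma}\qquad(\sigma\geq2).
\end{equation}

Fix a representative $x'$ of a class in $\cC_n$. It lies in a short disc, with centre $w$ say. Let $x$ reduce to this class in one step, and choose $\gamma$ as above with $\gamma x=x'$. Then $v=\gamma\infty$ is a short point. It determines $x=\gamma^{-1}x'$ modulo $1$, because it determines $\gamma^{-1}$ up to a left factor in $\Gamma_\infty$. Furthermore
$$c(x)=\lambda(v,x')=c(v)\,|x'-v|\,c(x').$$
Since $c(x)>c(x')$, the point $x'$ is not in the disc with centre $v$. Hence $v\neq w$ and $|x'-v|\geq\frac12|w-v|$. The short points are $\delta$-separated, so for $\sigma\geq\sigma_0$
$$\sum_{v\neq w}\bigl(c(v)\,|x'-v|\bigr)^{-2\sigma}\leq2\sum_{\nu=1}^\infty\Bigl(\frac{R\delta\nu}2\Bigr)^{-2\sigma}\leq\kappa .$$
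By induction $\sum_{x\in\cC_n}c(x)^{-2\sigma}\leq2k\kappa^nR^{-2\sigma}$. Therefore $D^0$ is holomorphic and bounded by $4k$ in $\sigma>\sigma_0$, and by (\ref{kappa}) it satisfies there
\begin{equation}\label{near}
\Bigl|\tfrac12R^{2s}D^0(s)-\sum_{j=1}^ke^{-s\ell_j}\Bigr|\leq\frac{k\kappa}{1-\kappa}\leq\frac\eps2 .
\end{equation}

\smallskip
\emph{Continuation to $K$.} Take any sequence of pairs $(g,\underline\ell)$ with $g\to\infty$. By Lemma \ref{normal} and the bound for $D^0$, the functions $D_{\underline\lambda(\underline\ell)}-D^0$ are holomorphic and locally uniformly bounded in $\{\sigma>\sigma_0,\ t>0\}$. By (\ref{far}) they tend to $0$ where $\sigma\geq2$. By Vitali's theorem they tend to $0$ uniformly on $K$. As the sequence was arbitrary, the convergence is uniform in $\underline\ell$. Since $R$ is fixed, this and (\ref{near}) prove the proposition.
\end{proof}

\section{Exponential sums with positive coefficients and their zeros}

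\subsection{Approximation away from the real axis}

\begin{lemma}\label{landau}
Let $K\subset\cQ$ be a closed rectangle, $P$ a complex polynomial and $\eps>0$. For every sufficiently large $A$ there is a continuous function $w:[0,A]\to(0,\infty)$ with
$$\Bigl|P(s)-\int_0^Aw(\ell)e^{-s\ell}\,d\ell\Bigr|\leq\eps\qquad(s\in K).$$
\end{lemma}

\begin{proof}
It is enough to show that $P$ lies in the closed convex cone in $C(K)$ generated by the functions $e^{-s\ell}$, $\ell\geq0$. Indeed, one then replaces the finitely many point masses of an approximating sum by narrow continuous bumps and adds a small positive constant.

Suppose that $P$ is not in this cone. By the Hahn--Banach theorem there is a complex measure $\mu$ on $K$ with $\Re\int P\,d\mu<0$ and
$$f(\ell):=2\,\Re\int_Ke^{-s\ell}\,d\mu(s)\geq0\qquad(\ell\geq0).$$
For large $\Re u$ the Laplace transform of $f$ is
$$G(u)=\int_0^\infty f(\ell)e^{-u\ell}\,d\ell=\int_K\frac{d\mu(s)}{u+s}+\int_K\frac{d\bar\mu(s)}{u+\bar s}=:G_1(u)+G_2(u).$$
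Here $G_1$ is holomorphic outside $-K$, and $G_2$ outside the mirror image $-\overline K$. In particular $G_1+G_2$ is holomorphic in a strip around the real axis. By Landau's theorem \cite[Chapter II, Theorem 5b]{W41} the abscissa of convergence of the Laplace transform of a non-negative function, if finite, is a singular point of the transform. So the abscissa is $-\infty$ and $G$ is entire.

The identity $G_1=G-G_2$ holds on the connected complement of the two rectangles, and it extends $G_1$ holomorphically over $-K$. The extension is entire and vanishes at infinity, so it is zero. Expanding $G_1$ at infinity we find $\int s^j\,d\mu=0$ for all $j\geq0$. This contradicts $\Re\int P\,d\mu<0$.
\end{proof}

\subsection{From approximate to exact zeros}

\begin{proof}[Proof of Theorem \ref{main}]
Put $s_j=1-\bar\rho_j$, and let $K'\subset\cQ$ be a closed rectangle whose interior contains $\{1-\bar\rho:\rho\in K\}$. Let
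$$P(s)=\prod_{j=1}^n(s-s_j)^{m_j},\qquad M=\deg P.$$
By Lemma \ref{normal} and Theorem \ref{classical} it suffices to find, in every large genus, a group for which $D_\Gamma/P$ is holomorphic and without zeros on $K'$.

Let $\mathcal A$ be the Banach space of functions continuous on $K'$ and holomorphic in its interior, with the supremum norm. Let $V\subset\mathcal A$ be the space of polynomials of degree less than $M$. By Hermite interpolation each $f\in\mathcal A$ has a unique decomposition
$$f=P\cdot\mathbf q(f)+\mathbf r(f),\qquad\mathbf q(f)\in\mathcal A,\quad\mathbf r(f)\in V .$$
The linear map $\mathbf r$ is bounded by Cauchy's estimates, and then $\mathbf q$ is bounded by the maximum principle. Fix $\eps>0$ with $3\eps\max\{\|\mathbf q\|,\|\mathbf r\|\}<1$.

Choose a real simplex $\Sigma\subset V$ which contains the closed unit ball of $V$, and call its vertices $p_0,\dots,p_{2M}$. Lemma \ref{landau} gives positive functions $w_\nu$ on a common interval $[0,A]$ for the polynomials $P+p_\nu$. For $p\in\Sigma$ with barycentric coordinates $b_\nu$ put $w_p=\sum b_\nu w_\nu$ and $W_p=\int_0^Aw_p$. Then
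\begin{equation}\label{e1}
\Bigl|P(s)+p(s)-\int_0^Aw_p(\ell)e^{-s\ell}\,d\ell\Bigr|\leq\eps\qquad(s\in K').
\end{equation}
For an integer $k\geq1$ define $0=\ell_0(p)<\ell_1(p)<\dots<\ell_k(p)=A$ by $\int_0^{\ell_j(p)}w_p=jW_p/k$. Since $w_p>0$, these points depend continuously on $p$. On $[0,A]$ the function $\ell\mapsto e^{-s\ell}$ has Lipschitz constant $|s|$. Hence
\begin{equation}\label{e2}
\Bigl|\int_0^Aw_p(\ell)e^{-s\ell}\,d\ell-\frac{W_p}k\sum_{j=1}^ke^{-s\ell_j(p)}\Bigr|\leq\frac{W_p\,|s|\,A}k .
\end{equation}
We fix $k$ so large that the right side is at most $\eps$, and $W_p\leq k$, for all $s\in K'$ and $p\in\Sigma$.

Now apply Proposition \ref{approx} to $K'$, $k$, $A$ and $\eps$. For $g\geq g_0$ put
$$f_p(s)=\frac{W_p}{2k}\,R^{2s}\,D_{\underline\lambda(\ell_1(p),\dots,\ell_k(p))}(s).$$
By Lemma \ref{cont} the map $p\mapsto f_p$ from $\Sigma$ to $\mathcal A$ is continuous. By (\ref{e1}), (\ref{e2}) and the proposition, $\|f_p-P-p\|\leq3\eps$. Since $\mathbf r(P+p)=p$ and $\mathbf q(P+p)=1$, it follows that
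$$\|p-\mathbf r(f_p)\|<1,\qquad\|\mathbf q(f_p)-1\|<1 .$$
By the first inequality $p\mapsto p-\mathbf r(f_p)$ maps $\Sigma$ into itself. By Brouwer's theorem it has a fixed point $p$, and for this point $\mathbf r(f_p)=0$. So $f_p=P\cdot\mathbf q(f_p)$, and by the second inequality $\mathbf q(f_p)$ has no zero in $K'$.
\end{proof}

\section{Resonances of order $3g-2$ in genus $g$}

In Theorem \ref{main} the genus depends on the data, and we have not estimated it. We now fix $g\geq1$ and put
$$m=3g-2,\qquad k=2m+1=6g-3 .$$
A resonance of order $m$ at a given point imposes $6g-4$ real conditions, as many as the Teichm\"uller space $\mathcal T_{g,1}$ has dimensions. We show that they can be satisfied.

\begin{theorem}\label{fixed}
For every $g\geq1$ there is $C>0$ such that each point $\rho$ with $\Re\rho\leq-C$ and $\Im\rho\geq C|\Re\rho|$ is a resonance of order $3g-2$ of some hyperbolic surface of genus $g$ with one cusp.
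\end{theorem}

Far to the right the series $D_\Gamma$ will be dominated by the $k$ edges of a triangulation, and at great height their phases can be varied almost without changing the lengths. This leads to the following finite problem.

\begin{lemma}\label{cheb}
Let $\xi_1,\dots,\xi_k$ be the zeros of the Chebyshev polynomial $T_k$, and put
$$\Phi_j(\theta)=\sum_{e=1}^k\xi_e^{\,j}\exp(-i\theta_e)\qquad(\theta\in\R^k,\ 0\leq j\leq m).$$
There is $\theta^0\in\R^k$ such that the map $(\Phi_0,\dots,\Phi_{m-1}):\R^k\to\C^m$ vanishes at $\theta^0$ and has surjective derivative there, and such that $\Phi_m(\theta^0)\neq0$.
\end{lemma}

\begin{proof}
Since $k$ is odd,
$$N(x)=k^2\,\frac{1-xT_k(x)}{1-x^2}$$
is a polynomial of degree $2m$. It is positive on $\R$, because $xT_k(x)<1$ for $|x|<1$, $xT_k(x)>1$ for $|x|>1$, and $N(\pm1)=k^2(1+k^2)/2$. Hence $N=UU^*$, where $U$ has degree $m$ and all its zeros in the upper half-plane, and $U^*$ is the polynomial with the conjugate coefficients. We have $T_k'(\xi_e)^2=k^2/(1-\xi_e^2)=N(\xi_e)$. So we can define real numbers $\theta_e^0$ by
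$$\exp(-i\theta^0_e)=U(\xi_e)/T_k'(\xi_e).$$
By Lagrange interpolation $\sum_eH(\xi_e)/T_k'(\xi_e)$ vanishes for polynomials $H$ of degree at most $k-2$, and does not vanish for those of degree $k-1$. Taking $H=x^jU$ we get $\Phi_j(\theta^0)=0$ for $j<m$ and $\Phi_m(\theta^0)\neq0$.

If the derivative were not surjective, its image would be annihilated by a non-zero functional $(z_j)\mapsto\Re\sum_{j<m}\alpha_jz_j$. For $H=\sum_{j<m}\alpha_jx^j$ this means that $H(\xi_e)U(\xi_e)$ is real for all $e$. Then $HU-H^*U^*$ has $k$ zeros and degree less than $k$, so $HU=H^*U^*$. As $U$ and $U^*$ are coprime, $U^*$ divides $H$. This is impossible, since $H\neq0$ and $\deg H<m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Let $\Theta\subset\R^k$ be the closed unit ball around $\theta^0$, and write $\Phi=(\Phi_0,\dots,\Phi_m)$. By Lemma \ref{cheb} there are $\eps_0>0$ and a continuous right inverse $\vartheta:\{z\in\C^m:|z|\leq\eps_0\}\to\Theta$ of $(\Phi_0,\dots,\Phi_{m-1})$ with $|\Phi_m\circ\vartheta|>\eps_0$. Let $\Psi:\Theta\to\C^{m+1}$ be any continuous map with $|\Psi-\Phi|\leq\eps_0$. Then $z\mapsto z-(\Psi_0,\dots,\Psi_{m-1})(\vartheta(z))$ maps the ball $|z|\leq\eps_0$ into itself. By Brouwer's theorem there is $\theta\in\Theta$ with
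\begin{equation}\label{stable}
\Psi_0(\theta)=\dots=\Psi_{m-1}(\theta)=0,\qquad\Psi_m(\theta)\neq0 .
\end{equation}

Fix an ideal triangulation and number its edges by $e=1,\dots,k$. Below, implied constants depend only on $g$. Write $s_0=1-\bar\rho=\sigma+it$. Let $0<\eta\leq1$, put $\tau=\eta t/\sigma$, and assume $\tau\geq1$. Choose any $\xi'\in\R^k$ with $|\xi_e'-\xi_e|<\eta$ for all $e$, and let $n_e$ be an integer nearest to $\tau\xi_e'/2\pi$. For $\theta\in\Theta$ put
\begin{equation}\label{choice}
u_e=\frac{2\pi n_e+\theta_e}\tau=\xi_e'+O(\tau^{-1}),\qquad\lambda_e=\exp\Bigl(\frac{\eta u_e}{2\sigma}\Bigr).
\end{equation}
Then $\lambda_e^{-2s_0}=\exp(-\eta u_e-i\theta_e)$.

For large $\sigma$ we have $|\log\lambda_e|\leq\frac1{20}$ for all $e$. Then $\underline\lambda$ is acute and $h=h(\underline\lambda)=O(1)$. By Lemma \ref{ford}(ii) every cusp other than the $x_i$ has $c(x)\geq2h\exp(-\frac3{20})\geq\frac32h$. So (\ref{tail}) gives
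$$\tfrac12h^{2s}D_{\underline\lambda}(s)=\sum_{e=1}^k\lambda_e^{-2s}+O\bigl((2/3)^{2\sigma}\bigr)\qquad(|s-s_0|\leq1).$$
For $0\leq j\leq m$ define
$$\Psi_j(\theta)=\Bigl(-\frac\sigma\eta\,\frac d{ds}\Bigr)^j\Bigl(\tfrac12h^{2s}D_{\underline\lambda}(s)\Bigr)\Big|_{s=s_0}.$$
These functions are continuous in $\theta$ by Lemma \ref{cont}. By Cauchy's estimates and (\ref{choice}), uniformly on $\Theta$,
\begin{align*}
\Psi_j(\theta)&=\sum_{e=1}^ku_e^{\,j}\exp(-\eta u_e-i\theta_e)+O\bigl((\sigma/\eta)^m(2/3)^{2\sigma}\bigr)\\
&=\Phi_j(\theta)+O\bigl(\eta+\tau^{-1}+(\sigma/\eta)^m(2/3)^{2\sigma}\bigr).
\end{align*}
We first fix $\eta$ small. If then $\sigma$ and $t/\sigma$ are large enough, which is the hypothesis on $\rho$, we have $|\Psi-\Phi|\leq\eps_0$. For a point $\theta$ as in (\ref{stable}) the function $D_{\underline\lambda}$ has a zero of order exactly $m$ at $s_0$. The theorem follows from Lemma \ref{normal}.
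\end{proof}

The freedom in the choice of $\xi'$ has a consequence for the resonances of a single surface at great height.

\begin{corollary}
For $g\geq2$ there is a non-empty open set $\mathcal U\subset\mathcal T_{g,1}$ in which the surfaces with a resonance of order $3g-2$ are dense. Given any function $\omega:(0,\infty)\to(0,1]$, the surfaces in a residual subset of $\mathcal U$ have the following property: there are points $\rho$ with $\Im\rho$ arbitrarily large such that the disc $|s-\rho|<\omega(\Im\rho)$ contains at least $3g-2$ resonances, counted with their orders.
\end{corollary}

\begin{proof}
Fix $\eta$ and a large $\sigma$ as in the preceding proof. Let $\mathcal U$ be the set of marked surfaces with lambda lengths $\exp(\eta\xi_e'/2\sigma)$, where $|\xi_e'-\xi_e|<\eta$. It is open, because forgetting the horocycle is an open map. For fixed $\xi'$ and $t\to\infty$, the surface constructed above for $\rho=1-\sigma+it$ tends by (\ref{choice}) to the point of $\mathcal U$ given by $\xi'$. So for each $n\geq1$ the surfaces with a resonance of order $m$ at a point $1-\sigma+it$ with $t>n$ are dense in $\mathcal U$.

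Let $\mathcal U_n\subset\mathcal U$ consist of the surfaces for which, for some $t>n$, the open disc of radius $\omega(t)$ around $1-\sigma+it$ contains at least $m$ resonances. This set is dense by what we have just shown. It is open by Lemmas \ref{normal} and \ref{cont} and Hurwitz's theorem. The set $\bigcap_n\mathcal U_n$ has the required property.
\end{proof}

\begin{remark}
We do not claim that $3g-2$ is the largest order which occurs in genus $g$. If the position of the resonance is left free, a count of parameters suggests that the order $3g-1$ occurs as well. We have not proved this.
\end{remark}

\end{document}
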